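\documentclass[12pt,leqno]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Lat}{\operatorname{Lat}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Nb}{\overline{\mathbb N}}
\newcommand{\M}{\mathfrak M}

\begin{document}

\title{On products of sets of synthesis and the tensor product formula
for CSL algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every non-discrete locally compact group contains a compact
set of spectral synthesis $E$ such that $E\times E$ is not a set of
spectral synthesis. We also show that the formula
$\Alg\mathcal L_1\bar\otimes\Alg\mathcal L_2=
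\Alg(\mathcal L_1\otimes\mathcal L_2)$ fails for commutative subspace
lattices, even synthetic ones. In both problems we determine the factors
for which no failure can occur: they are described by the approximation
property and by Kraus' property $S_\sigma$, respectively. The proofs
transfer synthesis between algebras of functions of one and of two
variables.
\end{abstract}

\section{Introduction}
Arveson \cite{arv} introduced synthesis for commutative subspace lattices
(CSL's) as an operator counterpart of spectral synthesis. The two notions
were matched by Froelich \cite{fro} for abelian groups, by Spronk and
Turowska \cite{st} for compact groups, and by Ludwig and Turowska
\cite{lt} for all second countable locally compact groups $G$: local
synthesis of $E\subset G$ is equivalent to operator synthesis of
$E^*=\{(s,t):st^{-1}\in E\}$. Their method, which originates with
Varopoulos \cite{var}, is to pull functions back along
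$(s,t)\mapsto st^{-1}$ and to return by averaging over the fibres. We use
this method to solve the product problem for both kinds of synthesis.

In harmonic analysis the problem asks whether the product of two sets of
spectral synthesis is a set of spectral synthesis. In operator theory it
asks whether the tensor product formula of Gilfeather, Hopenwasser and
Larson \cite{ghl},
\begin{equation}\label{atpf}
\Alg\mathcal L_1\bar\otimes\Alg\mathcal L_2=
\Alg(\mathcal L_1\otimes\mathcal L_2),
\end{equation}
holds for all CSL's. Here $\bar\otimes$ is the weak$^*$ closed spatial
tensor product. For projection lattices of von Neumann algebras,
(\ref{atpf}) is Tomita's commutation theorem. It also holds if one of the
lattices is a completely distributive CSL (\cite{hlm,kr1}) or a CSL of
finite width (\cite{hk}). Kraus related it to the slice map property
$S_\sigma$ \cite{kr2}, and showed that it can fail for general subspace
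lattices \cite{kr3}. The closest later work is that of Shulman, Todorov
and Turowska \cite{stt}, who proved the corresponding formula for minimal
masa-bimodules, and of Eleftherakis and Todorov \cite{et}, who connected
products of sets of synthesis with $S_\sigma$ and showed that $S_\sigma$
is preserved under weak$^*$ closed sums with masa-bimodules of finite
width. To our knowledge both questions have remained open.

We answer both in the negative. Every non-discrete locally compact group,
in particular the circle, contains a compact set of synthesis whose square
is not a set of synthesis (Theorem~\ref{product}). Formula (\ref{atpf})
fails with $\mathcal L_1=\mathcal L_2$ a synthetic CSL
(Theorem~\ref{csl}). More precisely, the product of a set of synthesis $E$
with every set of synthesis in the circle is a set of synthesis if and
only if $A(E)$ has the approximation property (Theorem~\ref{ap}), and a
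lattice $\mathcal L_1$ satisfies (\ref{atpf}) with every CSL if and only
if $\Alg\mathcal L_1$ has property $S_\sigma$ (Theorem~\ref{ssigma}).

These results come from one construction, given in Section~4. It places an
arbitrary separable operator space, as a complemented subspace, in the
predual of a synthetic masa-bimodule and in a restriction of the
Varopoulos algebra (Theorem~\ref{main}). The map $(s,t)\mapsto st^{-1}$ is
replaced there by a map onto a convergent sequence, and Haar measure on
the fibres by products of discretized Gaussian couplings. The statement
has a precedent in Milne's theorem \cite{milne} that every Banach space is
complemented in a uniform algebra. Concentrating a product measure near a
level set of an average is a known device in the theory of thin sets (see
\cite{lo}), and our use of uniformly bounded approximations to prove
synthesis follows Herz \cite{herz1}.

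\section{Preliminaries and notations}
We write $\hat\otimes$ and $\check\otimes$ for the projective and the
injective tensor product of Banach spaces, and
$j_{Y,Z}:Y\hat\otimes Z\to Y\check\otimes Z$ for the canonical map. By a
theorem of Grothendieck, $Y$ has the {\it approximation property} if and
only if $j_{Y,Z}$ is injective for every $Z$ (see \cite[Chapter~4]{ryan}).
Spaces without this property exist by \cite{enflo}.

For operator spaces we refer to \cite{er}. The dual of an operator space
$Z$ is normed by $M_r(Z^*)=CB(Z,M_r)$. Every weak$^*$ closed subspace of
$B(K)$, with $K$ a separable Hilbert space, is the dual of a separable
operator space.

Let $\mathcal S\subset B(K_1)$ and $\mathcal T\subset B(K_2)$ be weak$^*$
closed subspaces. Their {\it Fubini product}
$\mathcal S\otimes_F\mathcal T$ consists of the $x\in B(K_1\otimes K_2)$
with $(\id\otimes\omega_2)(x)\in\mathcal S$ and
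$(\omega_1\otimes\id)(x)\in\mathcal T$ for all normal functionals
$\omega_1,\omega_2$. It contains $\mathcal S\bar\otimes\mathcal T$, and
$\mathcal S$ has {\it property $S_\sigma$} if the two coincide for every
$\mathcal T$. By \cite{kr3} there are spaces, and even von Neumann
algebras, without $S_\sigma$. We call $\mathcal T$ a {\it retract} of a
weak$^*$ closed space $\mathcal U$ if there are weak$^*$ continuous
completely bounded maps $\alpha:\mathcal T\to\mathcal U$ and
$\beta:\mathcal U\to\mathcal T$ with $\beta\alpha=\id$.

The following routine facts apply to either tensor factor.

\begin{lemma}\label{retract}
a) Suppose that $j_{Y,Z}$ is not injective. This remains so if $Z$ is
replaced by a suitable separable subspace, or by any Banach space with a
complemented subspace isomorphic to $Z$.

b) Suppose that $\mathcal S\otimes_F\mathcal T\ne
\mathcal S\bar\otimes\mathcal T$. This remains so if $\mathcal T$ is
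replaced by a suitable space acting on a separable Hilbert space, or by
any space of which $\mathcal T$ is a retract.
\end{lemma}
\begin{proof}
a) Let $\sum y_i\otimes z_i$ be a non-zero element of the kernel. The same
series is a non-zero element of the kernel when $Z$ is replaced by the
closed span of the $z_i$. If $\iota:Z\to Z'$ has a bounded left inverse,
then $\id\otimes\iota$ is injective and maps $\ker j_{Y,Z}$ into
$\ker j_{Y,Z'}$.

b) Choose $x\in\mathcal S\otimes_F\mathcal T$ and a normal functional
$\omega$ which annihilates $\mathcal S\bar\otimes\mathcal T$ but not $x$.
There is a projection $P$ on $K_2$ with separable range such that $\omega$
factors through compression by $1\otimes P$. The compression of $x$ then
proves the first claim for the weak$^*$ closure of $P\mathcal TP$.

For the second claim, view $B(K_1)\bar\otimes\mathcal T$ as the space of
bounded matrices with entries in $\mathcal T$. Applied entrywise, $\alpha$
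and $\beta$ give weak$^*$ continuous maps $\id\otimes\alpha$ and
$\id\otimes\beta$. These respect both $\mathcal S\bar\otimes\,\cdot$ and
$\mathcal S\otimes_F\,\cdot$. Hence $(\id\otimes\alpha)(x)$ lies in
$\mathcal S\otimes_F\mathcal U$. It is not in
$\mathcal S\bar\otimes\mathcal U$, since $\id\otimes\beta$ maps it to $x$.
\end{proof}

For a locally compact group $G$ we denote by $A(G)$ the Fourier algebra
\cite{eym}. If $H$ is abelian, then $A(G\times H)=A(G)\hat\otimes A(H)$,
both sides being $L^1(\widehat H;A(G))$.

\section{Synthesis in one and in two variables}
Let $A$ be a regular semisimple commutative Banach algebra in which the
compactly supported elements are dense, and let $E$ be a closed subset of
its spectrum. Let $I(E)$ be the ideal of elements vanishing on $E$, and
$J(E)$ the closure of the set of elements with compact support disjoint
from $E$. The closed ideals with hull $E$ are those lying between $J(E)$
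and $I(E)$, and $E$ is a {\it set of (spectral) synthesis} if $J(E)=I(E)$.
For $A=A(G)$ we put $A(E)=A(G)/I(E)$.

\begin{lemma}\label{restr}
Let $\Sigma$ be a set of synthesis for $A$. A closed set $E\subset\Sigma$
is a set of synthesis for $A$ if and only if it is one for $A/I(\Sigma)$.
\end{lemma}
\begin{proof}
Every closed ideal of $A$ with hull $E$ contains $J(\Sigma)=I(\Sigma)$. So
the closed ideals with hull $E$ in the two algebras correspond
bijectively.
\end{proof}

A closed subgroup $G_0$ of $G$ is a set of synthesis \cite{tt}, and
$A(G)/I(G_0)$ is the Fourier algebra of $G_0$ \cite{herz2}. Hence, for
$E\subset G_0$, neither synthesis of $E$ nor the algebra $A(E)$ depends on
which of the two groups is used.

Now let $X$ be a Cantor set with a Borel probability measure $\mu$, and
put
$$V(X)=C(X)\hat\otimes C(X),\qquad T(X)=L^2(X)\hat\otimes L^2(X).$$
The Varopoulos algebra $V(X)$ is regular and semisimple, with spectrum
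$X\times X$. For closed $\kappa\subset X\times X$ we write
$V(\kappa)=V(X)/I(\kappa)$.

We use operator synthesis as in \cite{arv,sht,lt}. Elements of $T(X)$ are
functions defined outside a {\it marginally null} set, that is, a subset
of $(O\times X)\cup(X\times O)$ with $\mu(O)=0$. We have
$T(X)^*=B(L^2(X))$, with $\langle S,f\otimes g\rangle=(Sf,\bar g)$. Let
$\mathcal D$ be the multiplication masa and $P_U\in\mathcal D$ the
projection given by a Borel set $U$. We denote by $\M(\kappa)$ the
$\mathcal D$-bimodule of all operators $S$ such that $P_{U'}SP_U=0$
whenever $(U\times U')\cap\kappa$ is marginally null.

Let $\Phi(\kappa)$ be the space of $w\in T(X)$ which vanish on $\kappa$
outside a marginally null set. Let $\Phi_0(\kappa)$ be the closure of the
set of $w$ which vanish, in the same sense, on some countable union of
Borel rectangles containing $\kappa$. Then $\kappa$ is a {\it set of
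operator synthesis} if $\Phi_0(\kappa)=\Phi(\kappa)$. By \cite{arv,sht},
$\M(\kappa)=\Phi_0(\kappa)^\perp$, while $\Phi(\kappa)^\perp$ is the
smallest weak$^*$ closed $\mathcal D$-bimodule annihilated by exactly the
same pairs $(P_{U'},P_U)$ as $\M(\kappa)$.

For a locally constant function $w:X\times X\to M_d$ put
$$\|w\|_h=\inf\{\|u\|_\infty\|v\|_\infty:\ w(x,y)=v(y)^*u(x)\},$$
where $u,v$ are locally constant functions with values in the $r\times d$
matrices and $r$ is arbitrary. This is a norm, and we use it for finite
sets $X$ as well. If $d=1$ and $w(x,y)=v(y)^*u(x)$, then the inequalities
of Grothendieck and of Cauchy--Schwarz give
\begin{equation}\label{groth}
\|w\|_{V(X)}\le K_G\|u\|_\infty\|v\|_\infty,\qquad
\|w\|_{T(X)}\le\|u\|_2\|v\|_2,
\end{equation}
where $K_G$ is Grothendieck's constant.

The passage from two variables to one is made by the map
$Nu(s,t)=u(st^{-1})$. The next statement is classical (see
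\cite{var,saeki}). We include a proof because we need the exact kernel.

\begin{proposition}\label{N}
A non-discrete locally compact abelian group $G$ contains Cantor sets
$K_1,K_2$ such that $N$ maps $A(G)$ onto $C(K_1)\hat\otimes C(K_2)$ with
kernel $J(K_1K_2^{-1})$.
\end{proposition}
\begin{proof}
By \cite[2.5.5, 5.2.2]{rudin}, $G$ contains a Cantor set $K$ which is a
Kronecker set or a set of type $K_q$. Thus there is a closed subgroup
$\mathbb T_0\ne\{1\}$ of $\mathbb T$ such that the restrictions of
characters form a uniformly dense subset of $C(K,\mathbb T_0)$. Split $K$
into non-empty clopen sets $K_1,K_2$. For $a\in C(K,\mathbb T_0)$ put
$\tilde a(s,t)=a(s)\overline{a(t)}$. These functions separate the points
of $K_1\times K_2$, so $(s,t)\mapsto st^{-1}$ identifies $K_1\times K_2$
with $\Sigma=K_1K_2^{-1}$.

Put $\mathcal A=A(G)/J(\Sigma)$ and $V=C(K_1)\hat\otimes C(K_2)$. A
function $u$ which agrees near $\Sigma$ with an element of $A(G)$ defines
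a class $[u]\in\mathcal A$. The classes of characters have norm $c=\|[1]\|$,
and they span a dense subspace by Fourier inversion. Fourier inversion
also shows that $N$ induces a contraction $\mathcal A\to V$. Extending a
locally constant function on $\Sigma$ to a locally constant function near
$\Sigma$, we get a linear map $\Lambda$ into $\mathcal A$ with
$N\Lambda=\id$. It suffices to show that $\Lambda$ is bounded for the norm
of $V$ and has dense range.

Since $\{1\}$ is a set of synthesis for $A(\mathbb T)$, for each
$\delta>0$ there are $\varepsilon>0$ and $g\in A(\mathbb T)$ with
$\|g\|<\delta$ and $g(z)=z-1$ for $|z-1|<\varepsilon$. So if a character
$\gamma$ and $\lambda\in\mathbb T$ satisfy $|\gamma-\lambda|<\varepsilon$
on a set, then near that set $\gamma-\lambda$ agrees with
$\lambda g(\bar\lambda\gamma)$, a multiplier of $A(G)$ of norm less than
$\delta$.

Let $a\in C(K,\mathbb T_0)$ be locally constant and let $\gamma_i$ be
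characters converging to $a$ uniformly on $K$. Applying the last
observation on each of the finitely many level sets of $\tilde a$, we get
$[\gamma_i]\to\Lambda\tilde a$. Hence $\|\Lambda\tilde a\|\le c$. The
indicator of a clopen rectangle is a combination of four functions
$\tilde a$ with coefficients bounded in terms of $\mathbb T_0$. A locally
constant $f$ is a combination of indicators of clopen sets whose
coefficients have absolute sum at most $4\|f\|_\infty$. Therefore
$\Lambda$ is bounded.

Finally, given a character $\gamma$, choose a locally constant $a$ with
$|a-\gamma|<\varepsilon/3$ on $K$, and $\gamma_i$ as above. For large $i$
we have $|\gamma\bar\gamma_i-1|<\varepsilon$ on $\Sigma$, so
$\|[\gamma]-[\gamma_i]\|\le c\delta$. Thus
$\|[\gamma]-\Lambda\tilde a\|\le c\delta$, and the range is dense.
\end{proof}

\begin{cor}\label{transfer}
Let $\kappa$ be a set of synthesis for $V(X)$. Every non-discrete locally
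compact group $G$ contains a compact set of synthesis $E$, lying in a
closed abelian subgroup, such that $A(E)$ is isomorphic to $V(\kappa)$.
\end{cor}
\begin{proof}
The group $G$ has a non-discrete closed abelian subgroup. Indeed, if its
identity component is non-trivial, it has a non-trivial one-parameter
subgroup \cite{mz}. Otherwise it has an infinite compact open subgroup,
and every infinite compact group has an infinite abelian subgroup
\cite{zel}. In both cases we take the closure. So we may assume that $G$
is abelian. Identify the sets $K_1,K_2$ of Proposition~\ref{N} with $X$.
By that proposition $\Sigma=K_1K_2^{-1}$ is a set of synthesis and
$A(\Sigma)\simeq V(X)$. Apply Lemma~\ref{restr} to
$E=\{st^{-1}:(s,t)\in\kappa\}$.
\end{proof}

\section{Sets of synthesis and complemented subspaces}
This section contains the main construction. We begin with its finite
building block. Finite probability spaces $\Omega$ are assumed to have no
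points of measure zero. We write $L^2(\Omega)=\mathbb C1\oplus
L^2_0(\Omega)$ and let $\Pi$ be the projection onto the constants. A
measure $\nu$ on $\Omega\times\Omega$ defines an operator $T_\nu$ by
$$(T_\nu f,g)=\int f(s)\overline{g(t)}\,d\nu(s,t).$$

\begin{lemma}\label{block}
Let $\mathcal R$ be a finite set of real $d\times d$ matrices of norm at
most $1/2$, and let $0<\delta<1$. There are a finite probability space
$\Omega$ with more than one point, a function
$m:\Omega\times\Omega\to M_d$ with $\|m\|_h\le2$, and a linear complete
contraction $L:M_d\to B(L^2_0(\Omega))$ with the following property. For
each $a\in\mathcal R$ there are a probability measure $\nu_a$ carried by
$\{m=a\}$ and an operator $R_a$ on $L^2_0(\Omega)$ such that
$$\|R_a\|\le\|a\|^2,\qquad
\|T_{\nu_a}-1\oplus(L(a)+R_a)\|\le\delta.$$
\end{lemma}
\begin{proof}
Choose a power of two $q$ with $\sqrt{2/q}\le\delta/4$. Put
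$\eta=1/(qd^2)$ and $\varepsilon=(\delta/8)^4$. We first obtain the
equation $m=a$ up to an error $\eta$, and then remove the error.

Let $\gamma$ be the standard Gaussian measure on the real $\ell\times d$
matrices. For independent $t,t'$ with law $\gamma$ put
$s=ta+t'(1-a^*a)^{1/2}$, and let $\gamma_a$ be the law of $(s,t)$. Both
its marginals are $\gamma$. The operator $T_{\gamma_a}$ on $L^2(\gamma)$
is the second quantization of $1_\ell\otimes a$ (see
\cite[Chapter~4]{janson}). Thus it fixes the constants, acts as
$1_\ell\otimes a$ on the span of the coordinate functions, and leaves the
$k$th Wiener chaos invariant, with norm at most $\|a\|^k$ there. As
$\|a\|\le1/2$, Nelson's theorem \cite{nelson} says that it is a
contraction from $L^{3/2}$ to $L^3$. By H\"older's inequality, for every
Borel set $B$,
\begin{equation}\label{hyper}
\begin{split}
\int_B|f(s)g(t)|\,d\gamma_a&\le\gamma_a(B)^{1/4}
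\Big(\int|f(s)|^{4/3}|g(t)|^{4/3}d\gamma_a\Big)^{3/4}\\
&\le\gamma_a(B)^{1/4}\|f\|_2\|g\|_2 .
\end{split}
\end{equation}

As $\ell\to\infty$, the law of large numbers gives $t^*s/\ell\to a$,
$s^*s/\ell\to1$ and $t^*t/\ell\to1$ in probability. Fix $\ell$ so that,
for every $a\in\mathcal R$, the matrix $t^*s/(\|t\|\|s\|)$ is within
$\eta/2$ of $a$ with $\gamma_a$-probability at least $1-\varepsilon$.
Approximate $s\mapsto s/\|s\|$ within $\eta/4$ by a Borel function with
finitely many values, all contractions. Let $\Omega'$ be the set of values
taken with positive probability, equipped with the image of $\gamma$, and
let $\gamma_a'$ be the image of $\gamma_a$ on $\Omega'\times\Omega'$. Then
$$B_a=\{(s,t)\in\Omega'\times\Omega':\|t^*s-a\|\le\eta\}$$
satisfies $\gamma'_a(B_a)\ge1-\varepsilon$. The operator $T_{\gamma'_a}$
is the compression of $T_{\gamma_a}$ to the subspace $L^2(\Omega')$, which
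contains the constants. Hence
$$T_{\gamma'_a}=1\oplus(L'(a)+R'_a),$$
where $L'$ is a complete contraction, coming from the first chaos, and
$\|R_a'\|\le\|a\|^2$. Let $\nu'_a$ be $\gamma_a'$ conditioned on $B_a$. By
positivity and (\ref{hyper}),
\begin{equation}\label{cond}
\|T_{\nu'_a}\|\le2,\qquad
\|T_{\nu_a'}-T_{\gamma'_a}\|\le\varepsilon^{1/4}+2\varepsilon\le\delta/2 .
\end{equation}

Consider $a-t^*s$ as a function on the finite set of triples $(a,s,t)$
with $(s,t)\in B_a$. Each of its $d^2$ entries takes values in
$[-\eta,\eta]$, and so is $\eta$ times a convex combination of
$\pm1$-valued functions. Therefore
$$a-t^*s=\sum_{p=1}^r\sigma_p(a,s,t)C_p,\qquad \sigma_p=\pm1,\quad
C_p\in M_d,\quad\sum_p\|C_p\|\le1/q,$$
for some $r\ge1$. Let $\Xi$ be the tensor product of
$\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$ with the
symmetric Walsh--Hadamard matrix of order $q/2$. It has entries $\pm1$,
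zero row and column sums, and norm $\sqrt{2q}$. As a function on $[q]^2$,
where $[q]=\{1,\ldots,q\}$, it satisfies $\|\Xi\|_h\le q$. Give $[q]$ the
uniform probability. The probability measure $\rho_{\pm1}=(1\pm\Xi)/q^2$
is carried by $\{\Xi=\pm1\}$ and has operator $1\oplus(\pm\Xi/q)$. Any
tensor product of such operators, of whatever length, is within
$\sqrt{2/q}$ of $\Pi$.

Put $\Omega=\Omega'\times[q]^r$ and
$$m((s,\xi),(t,\zeta))=t^*s+\sum_{p=1}^r\Xi(\xi_p,\zeta_p)C_p .$$
Then $\|m\|_h\le2$. Define $\nu_a$ by choosing $(s,t)$ according to
$\nu_a'$ and then the pairs $(\xi_p,\zeta_p)$ independently according to
$\rho_{\sigma_p(a,s,t)}$. This measure is carried by $\{m=a\}$. Moreover,
$$|((T_{\nu_a}-T_{\nu_a'}\otimes\Pi)f,g)|\le\sqrt{2/q}
\int\|f(s,\cdot)\|_2\|g(t,\cdot)\|_2\,d\nu_a'
\le\frac\delta2\|f\|_2\|g\|_2 .$$
Together with (\ref{cond}) this proves the lemma, with
$L(a)=L'(a)\otimes\Pi$ and $R_a=R'_a\otimes\Pi$ extended by zero to
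$L^2_0(\Omega)$.
\end{proof}

\begin{theorem}\label{main}
Let $Z$ be a separable operator space. There are a Cantor set $X$, a Borel
probability measure $\mu$ on $X$ and a closed set
$\kappa\subset X\times X$ such that

a) $\kappa$ is a set of synthesis for $V(X)$, and $Z$ is isomorphic to a
complemented subspace of $V(\kappa)$;

b) $\kappa$ is a set of operator synthesis, and $Z^*$ is a retract of
$\M(\kappa)$.
\end{theorem}
\begin{proof}
{\it Step 1. An algebra of sequences.}
We may replace $Z$ by a space in which it is completely complemented. So
we assume that $Z$ is infinite dimensional, and then pass to
$Z\oplus_\infty\overline Z$, where the conjugate space $\overline Z$ is
normed by $\|[\bar z_{kl}]\|=\|[z_{kl}]\|$. The new space, still called
$Z$, has a conjugate-linear involution which is isometric on each
$M_d(Z)$ when applied entrywise. Let $Z_{\mathbb R}$ be its fixed space.
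Every $h\in M_d(Z)$ is $h'+ih''$, where $h',h''$ have entries in
$Z_{\mathbb R}$ and norm at most $\|h\|$.

Take a Markushevich basis of $Z_{\mathbb R}$ (see
\cite[Section~1.f]{ltz}) and complexify it. We obtain
$z_n\in Z_{\mathbb R}$ and $\varphi_n\in Z^*$ such that
$\varphi_n(z_k)=\delta_{nk}$, the $z_n$ span a dense subspace of $Z$, and
the $\varphi_n$ separate the points of $Z$. Replacing $(z_n,\varphi_n)$ by
$(z_n/c_n,c_n\varphi_n)$ with small $c_n>0$, we arrange that
\begin{equation}\label{small}
\|\varphi_n\|\le1,\qquad\sum_n\|\varphi_n\|^2\|z_n\|\le1 .
\end{equation}
Let $\Nb=\mathbb N\cup\{\infty\}$ be the one-point compactification and
put $\varphi_\infty=0$. For $h\in M_d(Z)$ let $\hat h(n)\in M_d$ be
obtained by applying $\varphi_n$ entrywise. Then
$\|\hat h(n)\|\le\|\varphi_n\|\|h\|$.

Let $\mathcal B_0$ be the algebra of locally constant functions on $\Nb$.
For $b\in M_d(\mathcal B_0)$ put
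$$b^\circ=\sum_n(b(n)-b(\infty))\otimes z_n\in M_d(Z),\qquad
|b|=\|b(\infty)\|+\|b^\circ\| .$$
The sum is finite, $b=b(\infty)+\widehat{b^\circ}$, and $\|b(n)\|\le|b|$.
Multiplication on either side by a constant contraction does not increase
$|b|$. For the pointwise tensor product of two such matrix functions we
have
$$(b\otimes c)^\circ=b(\infty)\otimes c^\circ+b^\circ\otimes c(\infty)
+\sum_n\widehat{b^\circ}(n)\otimes\widehat{c^\circ}(n)\otimes z_n,$$
and so, by (\ref{small}),
\begin{equation}\label{submult}
|b\otimes c|\le|b|\,|c| .
\end{equation}
The completion $\mathcal B$ of $\mathcal B_0$ is thus a Banach algebra,
equal to $\mathbb C\oplus_1Z$ as a Banach space. Since the $\varphi_n$
separate points, $\mathcal B$ is an algebra of functions on $\Nb$, namely
of the functions $\lambda+\hat z$.

{\it Step 2. The set $\kappa$ and the pull-back.}
Enumerate as $h_1,h_2,\ldots$ all square matrices of norm at most $1/2$
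whose entries are rational linear combinations of the $z_n$. Choose $r_j$
with $\hat h_j(n)=0$ for $n>r_j$, and $\delta_j>0$ with
$$\delta_j\Big(1+2\sum_{n\le r_j}\|z_n\|\Big)\le2^{-j}.$$
Apply Lemma~\ref{block} to the range of $\hat h_j$ and to $\delta_j$. We
obtain $\Omega_j$, $m_j$, $L_j$ and, for $a=\hat h_j(n)$, measures
$\nu_{j,n}$ and operators $R_{j,n}$. Let $X=\prod_j\Omega_j$, with the
product measure $\mu$, and put
$$\kappa_n=\{(x,y):m_j(x_j,y_j)=\hat h_j(n)\text{ for all }j\},\qquad
\kappa=\bigcup_{n\in\Nb}\kappa_n .$$
The map $n\mapsto(\hat h_j(n))_j$ is continuous and injective on the
compact space $\Nb$. Hence $\kappa$ is closed, and the map
$\pi:\kappa\to\Nb$ which equals $n$ on $\kappa_n$ is well defined and
continuous.

Let $\mathcal C$ be the algebra of locally constant functions on
$X\times X$. We claim that for every $b\in M_d(\mathcal B_0)$ there is
$W\in M_d(\mathcal C)$ such that
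\begin{equation}\label{lift}
W=b\circ\pi\ \text{ on }\kappa,\qquad\|W\|_h\le9|b| .
\end{equation}
The function $b\circ\pi$ is locally constant on $\kappa$, so it has
locally constant extensions. The infimum $\|b\|_\kappa$ of their norms is
a seminorm on $M_d(\mathcal B_0)$. The function $m_j$ shows that
$\|\hat h_j\|_\kappa\le2$. Seminorms are continuous on finite dimensional
spaces, so $\|\hat h\|_\kappa\le4\|h\|$ if the entries of $h$ are in the
real span of the $z_n$. Hence $\|\hat h\|_\kappa\le8\|h\|$ if they are in
the complex span. Adding the constant $b(\infty)$ gives
$\|b\|_\kappa\le8|b|$, and (\ref{lift}) follows.

{\it Step 3. The operators on the fibres.}
Put $T_j(n)=T_{\nu_{j,n}}$, and $T_I=\bigotimes_{j\in I}T_j$ for finite
$I\subset\mathbb N$. In orthonormal bases these are matrices over
$\mathcal B_0$. We claim that
\begin{equation}\label{TI}
|T_I|\le6 .
\end{equation}
Put $b_j(n)=L_j(\hat h_j(n))+R_{j,n}$. Then $b_j(\infty)=0$ and, by
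(\ref{small}),
$$|b_j|\le\|(L_j\otimes\id)(h_j)\|+\sum_n\|\hat h_j(n)\|^2\|z_n\|
\le\tfrac12+\tfrac14 .$$
The product $\bigotimes_{j\in I}(1\oplus b_j)$ is the direct sum of the
constant $1$ and of the products $\bigotimes_{j\in I'}b_j$ with
$\emptyset\ne I'\subset I$. The latter vanish at $\infty$ and have norm at
most one by (\ref{submult}). The norm of a direct sum of matrices over $Z$
is the maximum of their norms, so
$|\bigotimes_{j\in I}(1\oplus b_j)|\le2$ for every $I$. By the choice of
$\delta_j$ we have $T_j=(1\oplus b_j)+\Delta_j$ with
$|\Delta_j|\le2^{-j}$. Expanding the product and using (\ref{submult}), we
get $|T_I|\le2\prod_j(1+2^{-j})\le6$.

{\it Step 4. Averaging over the fibres.}
We treat a) and b) together. Let $(\mathcal E,\mathcal I)$ be either
$(V(X),I(\kappa))$ or $(T(X),\Phi(\kappa))$. In both cases $\mathcal C$ is
dense in $\mathcal E$. Let $\mathcal J\subset\mathcal I$ be the closure of
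the set of functions in $\mathcal C$ which vanish on $\kappa$. For
$b\in\mathcal B_0$ let $\theta(b)$ be the class modulo $\mathcal J$ of any
locally constant extension of $b\circ\pi$. By (\ref{lift}) and
(\ref{groth}) this extends to a bounded map
$$\theta:\mathcal B\to\mathcal E/\mathcal J .$$

For $k\ge0$ write $X=X_k\times X^k$, where $X_k=\prod_{j\le k}\Omega_j$.
Let $\nu_n^k=\bigotimes_{j>k}\nu_{j,n}$, a probability measure on
$X^k\times X^k$. For $s,t\in X_k$ and $w\in\mathcal C$ define
\begin{equation}\label{Q}
(Q_{s,t}w)(n)=\int w((s,x),(t,y))\,d\nu^k_n(x,y).
\end{equation}
Suppose that $f,g$ depend only on the first $l>k$ coordinates. With
$I=\{k+1,\ldots,l\}$ and $f_s=f(s,\cdot)$ we have
\begin{equation}\label{Qfg}
Q_{s,t}(f\otimes g)(n)=(T_I(n)f_s,\bar g_t),\qquad
|Q_{s,t}(f\otimes g)|\le6\|f_s\|_2\|g_t\|_2 .
\end{equation}
Hence $Q_{s,t}$ extends to a bounded map $\mathcal E\to\mathcal B$.

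Formula (\ref{Q}) remains valid for all $w\in\mathcal E$. For $V(X)$ this
is clear. For $T(X)$ note that, by (\ref{TI}),
$$\int|f(x)g(y)|\,d\nu_n^k\le6\|f\|_2\|g\|_2$$
for locally constant $f,g$ on $X^k$. Taking $f=1$ or $g=1$ shows that the
marginals of $\nu_n^k$ are absolutely continuous, so $\nu^k_n$ vanishes on
marginally null sets. By Fatou's lemma the inequality then holds for all
$f,g\in L^2(X^k)$. So the right side of (\ref{Q}) is well defined and
continuous on $T(X)$.

{\it Step 5. Synthesis.}
Let $\chi_{s,t}$ be the indicator of
$(\{s\}\times X^k)\times(\{t\}\times X^k)$. Multiplication by $\chi_{s,t}$
is bounded on $\mathcal E$ and preserves $\mathcal J$. Define
$$\Psi_k:\mathcal E\to\mathcal E/\mathcal J,\qquad
\Psi_kw=\sum_{s,t\in X_k}\chi_{s,t}\,\theta(Q_{s,t}w).$$
These maps are uniformly bounded. Indeed, let $f,g,I$ be as in
(\ref{Qfg}). By (\ref{lift}) and (\ref{TI}) there are locally constant
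matrix functions $u,v$ with $\|u\|_\infty\|v\|_\infty\le55$ and
$v(y)^*u(x)=T_I(\pi(x,y))$ on $\kappa$. Write $x|k\in X_k$ for the initial
part of $x\in X$. By (\ref{Qfg}), $\Psi_k(f\otimes g)$ is the class of the
function
$$(x,y)\mapsto\big(u(x)f_{x|k},\,v(y)\bar g_{y|k}\big).$$
Now $\|f_{x|k}\|_2\le\|f\|_\infty$ and
$\int\|f_{x|k}\|_2^2\,d\mu(x)=\|f\|_2^2$, and likewise for $g$. By
(\ref{groth}) the displayed function has norm at most
$55K_G\|f\|_\infty\|g\|_\infty$ in $V(X)$, and at most $55\|f\|_2\|g\|_2$
in $T(X)$. Thus $\|\Psi_k\|\le55K_G$ in both cases.

If $w\in\mathcal C$ depends only on the first $k$ coordinates of each
variable, then $Q_{s,t}w$ is the constant $w(s,t)$, and
$\Psi_kw=w+\mathcal J$. By density and uniform boundedness,
\begin{equation}\label{conv}
\Psi_kw\to w+\mathcal J\qquad\text{for every }w\in\mathcal E .
\end{equation}

For $s,t\in X_k$ consider the clopen set
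$$D=\{n\in\Nb:m_j(s_j,t_j)=\hat h_j(n)\text{ for }j\le k\}.$$
On the part of $\kappa$ where $\chi_{s,t}=1$ the map $\pi$ takes values in
$D$. Therefore
\begin{equation}\label{local}
\chi_{s,t}\,\theta(b)=\chi_{s,t}\,\theta(1_Db)
\end{equation}
for $b\in\mathcal B_0$, and by continuity for $b\in\mathcal B$. If
$n\in D$, then $((s,x),(t,y))\in\kappa_n$ for $\nu_n^k$-almost all
$(x,y)$. So for $w\in\mathcal I$ formula (\ref{Q}) shows that
$1_DQ_{s,t}w$ vanishes at every point of $\Nb$. It is therefore the zero
element of $\mathcal B$, and (\ref{local}) gives $\Psi_kw=0$. By
(\ref{conv}), $\mathcal I=\mathcal J$.

A locally constant function which vanishes on $\kappa$ vanishes on a
finite union of clopen rectangles containing $\kappa$. Hence $\mathcal J$
is contained in $J(\kappa)$ in the first case and in $\Phi_0(\kappa)$ in
the second. This proves both assertions about synthesis.

{\it Step 6. Complementation.}
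For $k=0$ there is a single map $Qw(n)=\int w\,d\nu_n^0$. As $\nu_n^0$ is
carried by $\kappa_n$, it vanishes on $\mathcal I$, and the induced map
satisfies $Q\theta=\id_{\mathcal B}$. Hence the composition of the bounded
maps
\begin{equation}\label{maps}
Z\to\mathcal E/\mathcal I,\quad z\mapsto\theta(\hat z),\qquad
\mathcal E/\mathcal I\to Z,\quad w+\mathcal I\mapsto(Qw)^\circ,
\end{equation}
is the identity of $Z$. This completes a).

For $\mathcal E=T(X)$ the dual of $\mathcal E/\mathcal I$ is $\M(\kappa)$.
Let $\beta:\M(\kappa)\to Z^*$ and $\alpha:Z^*\to\M(\kappa)$ be the
adjoints of the maps (\ref{maps}). They are weak$^*$ continuous and
$\beta\alpha=\id$. It remains to show that they are completely bounded.

By (\ref{Qfg}), the compression of $\alpha(\psi)$ to $L^2(X_l)$ is
$(\id\otimes\psi)(T_I^\circ)$, where $I=\{1,\ldots,l\}$. These subspaces
increase and have dense union, so $\|\alpha\|_{cb}\le6$ by (\ref{TI}).

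Next let $h\in M_d(Z)$ have entries in the span of the $z_n$, and
$\|h\|\le1$. By (\ref{lift}) there are locally constant $u,v$, with values
in the $r\times d$ matrices, such that $v(y)^*u(x)=\hat h(\pi(x,y))$ on
$\kappa$ and $\|u\|_\infty\|v\|_\infty\le10$. Define
$\tilde u,\tilde v:\mathbb C^d\to L^2(X)\otimes\mathbb C^r$ by
$\tilde u\xi=u(\cdot)\xi$ and $\tilde v\xi=v(\cdot)\xi$. For
$S\in\M(\kappa)$ we have
$$\big[\beta(S)(h_{kl})\big]_{k,l}
=\Big[\sum_i(Su_{il},v_{ik})\Big]_{k,l}
=\tilde v^*(S\otimes1_r)\tilde u .$$
As a function of $S$ the right side has completely bounded norm at most
$10$. Taking the supremum over $d$ and $h$ gives $\|\beta\|_{cb}\le10$.
\end{proof}

\section{Products of sets of spectral synthesis}
We now return to groups. Every Banach space carries an operator space
structure, so Theorem~\ref{main} and Corollary~\ref{transfer} give the
following.

\begin{cor}\label{universal}
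Let $G$ be a non-discrete locally compact group and $Z$ a separable Banach
space. There is a compact set of synthesis $E$, contained in a closed
abelian subgroup of $G$, such that $Z$ is isomorphic to a complemented
subspace of $A(E)$.
\end{cor}

The next lemma is a form of Tomiyama's criterion \cite{tom} for
semisimplicity of a tensor product.

\begin{lemma}\label{tom}
Let $G,H$ be locally compact groups with $H$ abelian, and let $E\subset G$
and $F\subset H$ be sets of synthesis. Then $E\times F$ is a set of
synthesis if and only if $j_{A(E),A(F)}$ is injective.
\end{lemma}
\begin{proof}
The kernel of the quotient map
$A(G)\hat\otimes A(H)\to A(E)\hat\otimes A(F)$ is the closure of
$I(E)\otimes A(H)+A(G)\otimes I(F)$. This ideal has hull $E\times F$. It
is contained in $J(E\times F)$, because $I(E)=J(E)$ and $I(F)=J(F)$, and
so it equals $J(E\times F)$. Thus $E\times F$ is a set of synthesis
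exactly when no non-zero $\tau\in A(E)\hat\otimes A(F)$ vanishes on
$E\times F$.

Elements of $\ker j_{A(E),A(F)}$ vanish on $E\times F$. Conversely, if
$\tau$ vanishes there, then $(\delta_x\otimes\id)\tau=0$ for all $x\in E$.
So for each $\psi\in A(F)^*$ the element $(\id\otimes\psi)\tau$ of $A(E)$
vanishes on $E$ and is zero. This means that $\tau\in\ker j_{A(E),A(F)}$.
\end{proof}

\begin{theorem}\label{product}
In every non-discrete locally compact group $G$ one can choose a compact
set of spectral synthesis $E_G$ so that $E_G\times E_H$ is not a set of
spectral synthesis in $G\times H$, for any two such groups $G,H$. In
particular, $E_G\times E_G$ is not a set of spectral synthesis.
\end{theorem}
\begin{proof}
By \cite{enflo} and Lemma~\ref{retract} there are separable spaces $Y,Z$
such that $j_{Y,Z}$ is not injective. Let $E_G$ be given by
Corollary~\ref{universal} for $Y\oplus Z$, and let $G_0$ be a closed
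abelian subgroup containing it. By Lemma~\ref{retract}, applied to each
factor, $j_{A(E_G),A(E_H)}$ is not injective. By Lemma~\ref{tom},
$E_G\times E_H$ is not a set of synthesis in $G_0\times H_0$. By the
remark after Lemma~\ref{restr} it is not one in $G\times H$.
\end{proof}

\begin{cor}
Let $G$ be a non-discrete second countable locally compact group and
$E=E_G$. With respect to Haar measure, $E^*$ is a set of operator
synthesis, but the product set
$$\{((s,s'),(t,t')):(s,t)\in E^*,\ (s',t')\in E^*\}$$
is not.
\end{cor}
\begin{proof}
The product set is $(E\times E)^*$. By \cite[Section~4]{lt}, a compact
subset $F$ of a second countable locally compact group is a set of
spectral synthesis if and only if $F^*$ is a set of operator synthesis.
\end{proof}

We can also say exactly which sets are good factors.

\begin{theorem}\label{ap}
Let $E$ be a set of spectral synthesis in a locally compact group $G$, and
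let $H$ be a non-discrete locally compact abelian group. The following are
equivalent:

a) $A(E)$ has the approximation property;

b) $E\times F$ is a set of synthesis for every set of synthesis
$F\subset H$;

c) $E\times F$ is a set of synthesis for every compact set of synthesis
$F\subset H$.
\end{theorem}
\begin{proof}
Lemma~\ref{tom} shows that a) implies b), and b) contains c). If a) fails,
then $j_{A(E),Z}$ is not injective for some separable $Z$. Let
$F\subset H$ be given by Corollary~\ref{universal} for this $Z$. By
Lemmas~\ref{retract} and \ref{tom}, $E\times F$ is not a set of synthesis.
\end{proof}

The sufficiency of a) is a direct consequence of \cite{tom}. What is new
is its necessity, and the fact that it can fail.

\section{Tensor products of CSL algebras}
A {\it subspace lattice} is a strongly closed lattice of projections
containing $0$ and $1$. It is a {\it CSL} if its elements commute. We
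write $\Alg\mathcal L$ for the algebra of operators which leave the ranges
of all its elements invariant, and $\Lat\mathcal A$ for the lattice of
invariant projections of $\mathcal A$. A CSL $\mathcal L$ is
{\it synthetic} \cite{arv} if $\Alg\mathcal L$ is the only weak$^*$ closed
algebra which contains a masa and has lattice $\mathcal L$.

The subspace lattice $\mathcal L_1\otimes\mathcal L_2$ is generated by the
projections $P_1\otimes1$ and $1\otimes P_2$ with $P_i\in\mathcal L_i$. An
operator leaves $P_1\otimes1$ invariant exactly when its slices leave
$P_1$ invariant, and similarly for $1\otimes P_2$. Hence, as observed in
\cite{kr2},
\begin{equation}\label{fubini}
\Alg(\mathcal L_1\otimes\mathcal L_2)=
\Alg\mathcal L_1\otimes_F\Alg\mathcal L_2 .
\end{equation}

\begin{proposition}\label{cslretract}
Every weak$^*$ closed space $\mathcal T$ of operators on a separable
Hilbert space is a retract of $\Alg\mathcal L$ for some synthetic CSL
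$\mathcal L$ on a separable Hilbert space.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{main} to the predual of $\mathcal T$. On
$L^2(X)\oplus L^2(X)$ consider
$$\mathcal A=\begin{pmatrix}\mathcal D&\M(\kappa)\\0&\mathcal D
\end{pmatrix}.$$
The corner $\M(\kappa)$ is a retract of $\mathcal A$, and hence so is
$\mathcal T$. An operator belongs to $\mathcal A$ if and only if it leaves
$(1-P_{U'})\oplus P_U$ invariant whenever $(U\times U')\cap\kappa$ is
marginally null. Indeed, the cases $U=\emptyset$ and $U'=\emptyset$ give
the triangular form with diagonal entries in $\mathcal D$, and the
remaining cases describe the corner. So $\mathcal A=\Alg\mathcal L$ for
$\mathcal L=\Lat\mathcal A$. This lattice is commutative because
$\mathcal A$ contains the masa $\mathcal D\oplus\mathcal D$.

Let $\mathcal A_1$ be a weak$^*$ closed algebra with lattice $\mathcal L$
which contains a masa. Then $\mathcal A_1\subset\mathcal A$, and the masa
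must be $\mathcal A\cap\mathcal A^*=\mathcal D\oplus\mathcal D$. The upper
right corner of $\mathcal A_1$ is a weak$^*$ closed $\mathcal D$-bimodule
annihilated by the same pairs $(P_{U'},P_U)$ as $\M(\kappa)$. As $\kappa$
is a set of operator synthesis, this corner is $\M(\kappa)$. Thus
$\mathcal A_1=\mathcal A$.
\end{proof}

\begin{theorem}\label{csl}
There is a synthetic CSL $\mathcal L$ on a separable Hilbert space such
that
$$\Alg\mathcal L\,\bar\otimes\Alg\mathcal L\ne
\Alg(\mathcal L\otimes\mathcal L).$$
In particular, a CSL algebra need not have property $S_\sigma$.
\end{theorem}
\begin{proof}
By \cite{kr3} and Lemma~\ref{retract} there are weak$^*$ closed spaces
$\mathcal S,\mathcal T$ on separable Hilbert spaces with
$\mathcal S\otimes_F\mathcal T\ne\mathcal S\bar\otimes\mathcal T$. Apply
Proposition~\ref{cslretract} to $\mathcal S\oplus\mathcal T$. Both
$\mathcal S$ and $\mathcal T$ are then retracts of $\Alg\mathcal L$. Now
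use Lemma~\ref{retract} in each factor, and (\ref{fubini}).
\end{proof}

\begin{theorem}\label{ssigma}
For an arbitrary subspace lattice $\mathcal L_1$ the following are
equivalent:

a) $\Alg\mathcal L_1$ has property $S_\sigma$;

b) formula (\ref{atpf}) holds for every subspace lattice $\mathcal L_2$;

c) formula (\ref{atpf}) holds for every synthetic CSL $\mathcal L_2$ on a
separable Hilbert space.
\end{theorem}
\begin{proof}
By (\ref{fubini}), a) implies b), and b) contains c). If a) fails, then by
Lemma~\ref{retract} the two tensor products of $\Alg\mathcal L_1$ with
some separably acting space $\mathcal T$ differ. Let $\mathcal L_2$ be
given by Proposition~\ref{cslretract} for $\mathcal T$. By
Lemma~\ref{retract} and (\ref{fubini}), formula (\ref{atpf}) fails for
$\mathcal L_2$.
\end{proof}

The connection between a) and b) is due to Kraus \cite{kr2,kr3}.
Theorem~\ref{ssigma} shows that restricting $\mathcal L_2$ to commutative
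lattices does not weaken the condition.

\begin{cor}
Formula (\ref{atpf}) can fail when $\Alg\mathcal L_1$ is a von Neumann
algebra and $\mathcal L_2$ is a synthetic CSL.
\end{cor}
\begin{proof}
Take a von Neumann algebra without $S_\sigma$ \cite{kr3}, let
$\mathcal L_1$ be the projection lattice of its commutant, and apply
Theorem~\ref{ssigma}.
\end{proof}

\begin{remark}\rm
As in \cite{kr2,kr3,et}, the left side of (\ref{atpf}) is closed in the
weak$^*$ topology. We do not treat the variant in which it is closed in
the weak operator topology.
\end{remark}

\end{document}
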